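\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mtheorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Random iterations of monotone maps]
{Random iterations of monotone maps on $\R^k$: synchronization and the optimal rate in the invariance principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider i.i.d.\ random iterations of increasing and decreasing maps of a closed subset of $\R^k$ under a splitting condition. Matias and Silva proved a functional central limit theorem for such iterations. We prove that the partial sums stay almost surely within $O(\log n)$ of a Brownian motion, and that the Prokhorov distance in the functional central limit theorem is of order $n^{-1/2}\log n$. Both rates are optimal for every nondegenerate observable in our class. The maps need not be continuous, and the state space need not be connected or bounded. The proof applies to Markov chains with a spectral gap on a space of functions, irreducible or not. In particular, it gives the rate $O(\log n)$ for the doubling map, as conjectured by Cuny, Dedecker, Korepanov and Merlev\`ede.
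\end{abstract}

\maketitle

\section{Introduction}

Let $X=\{X_n\}$ be a sequence of independent and identically distributed (i.i.d.) random variables in a measurable space $E$, and let $f_\alpha\colon S\to S$, $\alpha\in E$, be a measurable family of maps. If $Z_0$ is independent of $X$, then
\begin{equation}\label{chain}
Z_n=f_{X_{n-1}}\circ\dots\circ f_{X_0}(Z_0)
\end{equation}
is a Markov chain, known as an \emph{i.i.d.\ random iteration of maps}. In this paper $S$ is a subset of $\R^k$ and the maps are monotone. We ask how closely the sums
\[
\Sigma_n=\phi(Z_1)+\dots+\phi(Z_n)
\]
of a centered observable $\phi$ can follow a Brownian motion.

The basic hypothesis for monotone iterations is the \emph{splitting condition}, which Dubins and Freedman \cite{DF} introduced to prove asymptotic stability on an interval. For the componentwise order of $\R^k$, stability and, for non-decreasing maps, a functional central limit theorem (FCLT) are proved in \cite{BL,BM}. Matias and Silva \cite{MS} treated continuous maps of a connected set which preserve or reverse a strict orthant order. They obtained a pullback attractor. Assuming also that all images eventually lie in one bounded set, they obtained exponential synchronization and an FCLT, without a rate, for Lipschitz observables. See \cite{FS,KS} for recent stability criteria for monotone chains, and \cite{FGS} for synchronization of order-preserving systems.

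The sharp form of the FCLT for independent summands is the theorem of Koml\'os, Major and Tusn\'ady \cite{KMT}: sums of i.i.d.\ variables with an exponential moment can be coupled with a Brownian motion with error $O(\log n)$. Merlev\`ede and Rio \cite{MR} extended this to bounded observables of geometrically ergodic Markov chains. Their proof uses regeneration, and hence irreducibility. Monotone iterations often lack this property: with finitely many maps, the chain started at a point never leaves a countable set, while its stationary measure may have no atoms.

Without irreducibility the known rates are weaker. Berkes, Liu and Wu \cite{BLW} reached $o(n^{1/p})$ for functions of i.i.d.\ sequences; see \cite{CDM1} for random iterations. Cuny, Dedecker, Korepanov and Merlev\`ede \cite{CDKM} reached $O((\log n)^2)$ for expanding maps with exponential tails of return times, and their method gives powers of $\log n$ for random iterations \cite{CDM2}. They conjectured that the rate for the doubling map is $O(\log n)$ \cite[Section 1]{CDKM}; see \cite[Remark 2.24]{Ha} for a similar question. Up to time reversal the doubling map is the random iteration of $x/2$ and $(x+1)/2$. So, as far as we know, the optimal rate was open even for this simplest system with the splitting property.

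Our main result, Theorem~\ref{T2}, gives the rate $O(\log n)$ for monotone iterations with the splitting property, from every initial distribution, and shows that it cannot be improved. It applies to all systems and observables in the FCLT of \cite{MS}. We first remove continuity, connectedness and strictness of the order from the stability and synchronization theorems of \cite{MS}, see Theorem~\ref{T1}. This step is elementary, and it yields a spectral gap for the transfer operator. The main work is to show that a spectral gap alone implies the logarithmic rate, see Theorem~\ref{T3}.

The strategy is to cut time into blocks of length comparable to $\log n$ and to add independent noise to $\Sigma_n$ at the ends of the blocks. This noise does not accumulate. We show that the perturbed block sums are close in total variation to a sequence $U'_{i-1}+U_i$, where the pairs $(U_i,U_i')$ are i.i.d. After regrouping, we are left with the independent variables $U_i+U_i'$. Their law is known precisely enough to run the dyadic construction of \cite{KMT} with an error comparable to the length of one block.

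The replacement of the blocks by independent pairs, Proposition~\ref{decouple}, is the new step. It was suggested by the renormalization of matrix product states \cite{VC}, where long blocks reduce to products of pairs. The other tools are classical: the Nagaev--Guivarc'h method \cite{HH}, the saddle point method for local large deviations \cite{Ri}, and the conditional quantile transform of \cite{KMT}. Auxiliary noise was used to suppress high frequencies in the invariance principle by Gou\"ezel \cite{Gou}.

\subsection*{Organization of the paper}
Section~\ref{results} contains the definitions and statements. Theorem~\ref{T1} is proved in Section~\ref{p1}. In Section~\ref{p2} we deduce Theorem~\ref{T2} and Corollary~\ref{C1} from Theorem~\ref{T3}. Section~\ref{p3} proves Theorem~\ref{T3} and Corollary~\ref{C2}.

\section{Statements of results}\label{results}

\subsection{General setting}
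Let $S\subset\R^k$ be nonempty and closed, and let $f\colon E\times S\to S$ be measurable, with $f_\alpha=f(\alpha,\cdot)$. The sequence $X$ is defined on a complete probability space $(\Omega,\PP)$, and $\nu$ is the law of $X_0$. We write
\[
f^n_\omega=f_{X_{n-1}(\omega)}\circ\dots\circ f_{X_0(\omega)},\qquad
\hat f^n_\omega=f_{X_0(\omega)}\circ\dots\circ f_{X_{n-1}(\omega)} .
\]
The \emph{transfer operator} is $Pg(x)=\int g(f_\alpha(x))\,d\nu(\alpha)$. A probability measure $\mu$ is \emph{stationary} if $\mu(Pg)=\mu(g)$ for all bounded Borel $g$, where $\mu(g)=\int g\,d\mu$.

We fix a Borel partial order $\preceq$ on $S$ with two properties.
\begin{enumerate}
\item[(O1)] There are linearly independent linear forms $\lambda_1,\dots,\lambda_k$ on $\R^k$ such that $x\preceq y$ implies $\lambda_s(x)\le\lambda_s(y)$ for all $s$.
\item[(O2)] If $u_1\preceq u_2\preceq\cdots$ and $u_i\to u$, then $u_1\preceq u$. The same holds for $\succeq$.
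\end{enumerate}
The order defined by any closed convex cone containing no line has these properties. So does the relation ``$x=y$ or $x<_Jy$'', where $<_J$ is the order of \cite{MS}: $x_i<y_i$ for $i\in J$ and $x_i>y_i$ for $i\notin J$.

A map from $S$ to $S$ or to $\R$ is \emph{increasing} if it preserves the non-strict order, \emph{decreasing} if it reverses it, and \emph{monotone} in either case. For sets, $S_1\preceq S_2$ means that $x\preceq y$ for all $x\in S_1$ and $y\in S_2$. For $\alpha\in E^m$ put $F_\alpha=f_{\alpha_0}\circ\dots\circ f_{\alpha_{m-1}}$.

\begin{definition}
An i.i.d.\ random iteration $(f,X)$ of monotone maps satisfies the \emph{splitting condition} with constants $m\ge1$ and $\delta\in(0,1)$ if there are measurable sets $A,B\subset E^m$ with $\nu^m(A)\ge\delta$ and $\nu^m(B)\ge\delta$ such that
\[
F_\alpha(S)\preceq F_\beta(S)\qquad\text{for all }\alpha\in A,\ \beta\in B .
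\]
\end{definition}

This includes the splitting conditions of \cite{BL,DF,MS}.

\subsection{Stationary measures and synchronization}
For a real function $g$ put $\osc g=\sup g-\inf g$.

\begin{mtheorem}\label{T1}
Let $(f,X)$ be an i.i.d.\ random iteration of monotone maps on $S$ satisfying the splitting condition with constants $m$ and $\delta$.
\begin{enumerate}
\item[(i)] For every bounded monotone Borel function $g\colon S\to\R$ and every $n\geq0$,
\[
\EE\osc(g\circ f^n_\omega)\le(1-\delta)^{\lfloor n/m\rfloor}\osc g .
\]
\item[(ii)] Almost surely,
\begin{equation}\label{rate}
\limsup_{n\to\infty}\frac1n\log\diam\hat f^n_\omega(S)\le\frac1m\log(1-\delta).
\end{equation}
Hence $\hat f^n_\omega(x)$ converges, uniformly in $x\in S$, to a point $\hat Z(\omega)\in S$.
\item[(iii)] The law $\mu$ of $\hat Z$ is the only stationary measure, and $Z_n$ converges in distribution to $\mu$ for every initial distribution.
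\item[(iv)] If $\int\log(1+|x|)\,d\mu<\infty$, then \eqref{rate} also holds almost surely for $f^n_\omega$.
\end{enumerate}
\end{mtheorem}

Items (ii) and (iii) contain \cite[Theorem 1]{MS}; for the componentwise order, compare (iii) with \cite{BL,BM}. Item (iv) gives exponential synchronization under a logarithmic moment, in place of the boundedness hypothesis of \cite[Theorem 2]{MS}. The maps $x/2$ and $(x+1)/2$ of $[0,1]$, chosen with equal probabilities, give equality in \eqref{rate} with $m=1$ and $\delta=1/2$.

\subsection{The optimal rate in the invariance principle}

\begin{definition}
A bounded Borel function $\phi$ on $S$ is \emph{regular} if, for some $\theta\in(0,1)$,
\[
[\phi]_\theta:=\sup_{n\ge0}\ \sup_{x,y\in S}\ \theta^{-n}\,\EE\big|\phi(f^n_\omega(x))-\phi(f^n_\omega(y))\big|<\infty .
\]
\end{definition}

By Theorem~\ref{T1}(i) and Jensen's inequality, $H(g_1,\dots,g_r)$ is regular whenever $H$ is H\"older continuous and the $g_i$ are bounded monotone Borel functions. This covers differences of bounded monotone functions and, when $S$ is bounded, all H\"older functions. In general, a H\"older function agrees on any given bounded subset of $S$ with a regular one: extend it to $\R^k$ and truncate the coordinates $\lambda_s$.

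For a regular real $\phi$ with $\mu(\phi)=0$, we shall see that the limit
\begin{equation}\label{variance}
\sigma^2=\lim_{n\to\infty}\frac1n\,\EE_\mu\Sigma_n^2
\end{equation}
exists. The subscript indicates the initial distribution. All Brownian motions below are standard, and are defined on an extension of the probability space.

\begin{mtheorem}\label{T2}
Let $(f,X)$ be an i.i.d.\ random iteration of monotone maps on $S$ satisfying the splitting condition. Let $\phi\colon S\to\R$ be regular, with $\mu(\phi)=0$ and $\sigma>0$. There is a constant $C$ such that the following holds for every initial distribution.
\begin{enumerate}
\item[(i)] There is a Brownian motion $W$ such that
\[
\Sigma_n=\sigma W(n)+O(\log n)\qquad\text{almost surely.}
\]
\item[(ii)] For every $n\ge2$ and $t\ge0$ there is a Brownian motion $W$ such that
\[
\PP\Big(\max_{j\le n}|\Sigma_j-\sigma W(j)|>C(\log n+t)\Big)\le Ce^{-t}.
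\]
\item[(iii)] For every coupling of the chain with a Brownian motion $W$,
\[
\liminf_{n\to\infty}\frac1{\log n}\max_{j\le n}|\Sigma_j-\sigma W(j)|\ge\frac{\sigma^2}{4\|\phi\|_\infty}\qquad\text{almost surely.}
\]
\end{enumerate}
\end{mtheorem}

The coupling in (ii) depends on $t$. We do not claim that a single coupling works for all $t$, as it does in \cite{KMT}.

In \cite[Theorem 3]{MS}, $\phi$ is Lipschitz and the chain lies in a fixed bounded set from a fixed time on. On the closure of that set $\phi$ agrees with a regular function. Thus (i) applies in that setting, and it implies the FCLT proved there. We also obtain the exact speed of convergence. Let $Y_n\in C[0,1]$ be the polygonal line with vertices $Y_n(j/n)=\Sigma_j/(\sigma\sqrt n)$, $0\le j\le n$.

\begin{corollary}\label{C1}
Under the hypotheses of Theorem~\ref{T2}, let $d_n$ be the Prokhorov distance, for the uniform norm, between the law of $Y_n$ and the Wiener measure. There are $c,C>0$ such that, for all large $n$ and every initial distribution,
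\[
c\,\frac{\log n}{\sqrt n}\le d_n\le C\,\frac{\log n}{\sqrt n}.
\]
\end{corollary}

\begin{remark}\label{degenerate}
If $\sigma=0$, then $\Sigma_n$ is almost surely bounded, so (i) remains true. This case can occur for a non-constant Lipschitz observable. Take the maps $x/3$ and $(x+2)/3$ of $[0,1]$, a common Lipschitz left inverse $h$, and $\phi(x)=x-h(x)$. Then $\Sigma_n=Z_n-Z_0$.
\end{remark}

\subsection{Markov chains with a spectral gap}
In this subsection $S$ is any measurable space, $P$ is a Markov kernel on $S$ with a stationary probability measure $\mu$, and $\phi\colon S\to\R$ is bounded and measurable with $\mu(\phi)=0$.

\begin{assumption}\label{gap}
There are a complex Banach space $(\mathcal B,\|\cdot\|)$ of measurable functions on $S$, a measurable function $w\colon S\to[1,\infty)$, and constants $C>0$ and $\theta\in(0,1)$ such that:
\begin{enumerate}
\item[(a)] $\mu(w)<\infty$, $Pw\le Cw$, and $|g|\le\|g\|\,w$ for all $g\in\mathcal B$;
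\item[(b)] $1\in\mathcal B$, and $P$ and $g\mapsto\phi g$ are bounded operators on $\mathcal B$;
\item[(c)] $\|P^ng-\mu(g)\|\le C\theta^n\|g\|$ for all $g\in\mathcal B$ and $n\ge0$.
\end{enumerate}
\end{assumption}

\begin{mtheorem}\label{T3}
Under Assumption~\ref{gap} the limit \eqref{variance} exists. If $\sigma>0$, then conclusions \textup{(i)} and \textup{(ii)} of Theorem~\ref{T2} hold for every Markov chain $Z_n$ with kernel $P$ such that $\sup_n\EE w(Z_n)<\infty$. The constant depends on the initial distribution only through this supremum.
\end{mtheorem}

There is no irreducibility, smoothness or non-lattice hypothesis. Theorem~\ref{T2} uses only $w=1$. The weight is included to allow for spaces such as those used for geometrically ergodic chains and for the towers of Young \cite{Y}.

\begin{corollary}\label{C2}
Suppose that Assumption~\ref{gap} holds, that $\sigma>0$, and that $P$ is the transfer operator of a $\mu$-preserving map $T\colon S\to S$, that is, $\mu(h\,Pg)=\mu(g\,(h\circ T))$ for all bounded measurable $g,h$. Then, on an extension of $(S,\mu)$, there is a Brownian motion $W$ such that
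\[
\sum_{j=0}^{n-1}\phi\circ T^j=\sigma W(n)+O(\log n)\qquad\text{almost surely.}
\]
In particular, this holds for $T(x)=2x \bmod 1$ with Lebesgue measure and every centered $\phi$ with $\sigma>0$ that is H\"older continuous or of bounded variation.
\end{corollary}

The last assertion proves the conjecture of \cite{CDKM} for the doubling map. By the Ruelle--Perron--Frobenius theorem \cite[Theorem 2.2]{PP}, the corollary also applies to H\"older observables of a mixing one-sided subshift of finite type with the Gibbs measure of a H\"older potential.

\section{Proof of Theorem \ref{T1}}\label{p1}

The suprema over $S$ used below, and the events that a given composition is increasing, are universally measurable by the measurable projection theorem. We integrate them with respect to the completed measures. The first lemma is a version, for oscillations, of the contraction estimate of \cite{DF}.

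\begin{lemma}\label{onestep}
If $g\colon S\to\R$ is bounded, monotone and Borel, then
\[
\int\osc(g\circ F_\alpha)\,d\nu^m(\alpha)\le(1-\delta)\osc g .
\]
\end{lemma}

\begin{proof}
We may assume that $g$ is increasing. Let $c=\sup_{\alpha\in A}\sup (g\circ F_\alpha)$. By the splitting condition, $\inf(g\circ F_\beta)\ge c$ for $\beta\in B$. Therefore
\begin{align*}
\int\sup(g\circ F_\alpha)\,d\nu^m(\alpha)&\le\delta c+(1-\delta)\sup g,\\
\int\inf(g\circ F_\alpha)\,d\nu^m(\alpha)&\ge\delta c+(1-\delta)\inf g .
\end{align*}
Subtracting gives the claim.
\end{proof}

Put $G_j=\hat f^{jm}_\omega$. The sets $G_j(S)$ are nested. The next lemma takes the place of connectedness and continuity.

\begin{lemma}\label{sandwich}
Almost surely, there are infinitely many $j$ for which some $u_j\in G_j(S)$ satisfies $G_{j+1}(S)\preceq\{u_j\}$, and infinitely many $j$ for which some $v_j\in G_j(S)$ satisfies $\{v_j\}\preceq G_{j+1}(S)$.
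\end{lemma}

\begin{proof}
The splitting condition provides $z^+,z^-\in S$ with $F_\alpha(S)\preceq\{z^+\}$ for all $\alpha\in A$ and $\{z^-\}\preceq F_\beta(S)$ for all $\beta\in B$. If $G_j$ is increasing and $(X_{jm},\dots,X_{jm+m-1})\in A$, take $u_j=G_j(z^+)$. If $G_j$ is not increasing, hence decreasing, and this block lies in $B$, take $u_j=G_j(z^-)$. Given $X_0,\dots,X_{jm-1}$, one of these cases occurs with probability at least $\delta$. By the conditional Borel--Cantelli lemma this happens infinitely often. Exchanging the roles of $A$ and $B$ gives the points $v_j$.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
Condition on $X_0,\dots,X_{jm-1}$ and apply Lemma~\ref{onestep} to the monotone function $g\circ G_j$. By induction, $\EE\osc(g\circ G_j)\le(1-\delta)^j\osc g$. Since $\osc(g\circ\hat f^n_\omega)$ is non-increasing in $n$ and has the same law as $\osc(g\circ f^n_\omega)$, item (i) follows.

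Let $(1-\delta)^{1/m}<r<1$ and $g_s=\arctan\circ\lambda_s$. By (i), Markov's inequality and the Borel--Cantelli lemma, almost surely
\begin{equation}\label{arctan}
\osc(g_s\circ\hat f^n_\omega)\le r^n\quad\text{and}\quad\osc(g_s\circ f^n_\omega)\le r^n
\end{equation}
for all $s$ and all large $n$. By Lemma~\ref{sandwich} and (O1), the nested sets $\hat f^n_\omega(S)$ are eventually bounded. Since $\arctan$ is bi-Lipschitz on bounded sets and $S$ is closed, item (ii) follows.

Let $\hat Z'$, $u_j'$ and $v'_j$ be the points given by (ii) and Lemma~\ref{sandwich} for the shifted sequence $X_1,X_2,\dots$. Along the indices for which they are defined, $u_j'$ decreases to $\hat Z'$ and $v_j'$ increases to $\hat Z'$. By (O2), $v_i'\preceq\hat Z'\preceq u_j'$. So $\lambda_s(f_{X_0}(\hat Z'))$ lies between $\lambda_s(f_{X_0}(v_i'))$ and $\lambda_s(f_{X_0}(u_j'))$. Now $f_{X_0}(u'_j)\in\hat f^{jm+1}_\omega(S)$, so $f_{X_0}(u'_j)\to\hat Z$, and likewise $f_{X_0}(v_i')\to\hat Z$. Hence $f_{X_0}(\hat Z')=\hat Z$ almost surely. As $\hat Z'$ has law $\mu$ and is independent of $X_0$, the measure $\mu$ is stationary. The rest of (iii) is Letac's argument \cite{Le}: $Z_n$ has the same law as $\hat f^n_\omega(Z_0)$, which converges to $\hat Z$.

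For (iv), let $Z_n$ be the stationary chain. The moment condition and the Borel--Cantelli lemma give $\log(1+|Z_n|)=o(n)$ almost surely. Let $z=\lambda_s(Z_n)$ and $y\in\lambda_s(f^n_\omega(S))$. Since $Z_n\in f^n_\omega(S)$, \eqref{arctan} shows that $h=\arctan y-\arctan z$ satisfies $|h|\le r^n$ for large $n$. Thus, uniformly in $y$,
\[
|y-z|=\frac{(1+z^2)\,|\tan h|}{|1-z\tan h|}\le r^ne^{o(n)} .
\]
Letting $r$ decrease to $(1-\delta)^{1/m}$ completes the proof. \qed

\section{Proof of Theorem \ref{T2}}\label{p2}

Choose $\theta$ with $[\phi]_\theta<\infty$. Let $\mathcal B$ be the space of bounded complex Borel functions with
\[
\|g\|=\|g\|_\infty+[g]_\theta<\infty .
\]
It is complete, because $[\,\cdot\,]_\theta$ is lower semicontinuous under uniform convergence. It contains the constants, and $[\phi g]_\theta\le\|\phi\|_\infty[g]_\theta+[\phi]_\theta\|g\|_\infty$. Since
\[
Pg(f^n_\omega(x))=\EE\big(g(f^{n+1}_\omega(x))\mid X_0,\dots,X_{n-1}\big),
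\]
we have $[Pg]_\theta\le\theta[g]_\theta$. The term $n=0$ of the seminorm gives $\|g-\mu(g)\|_\infty\le[g]_\theta$. Therefore
\[
\|P^ng-\mu(g)\|\le2[P^ng]_\theta\le2\theta^n\|g\| .
\]
So Assumption~\ref{gap} holds with $w=1$, and Theorem~\ref{T3} gives \eqref{variance} and items (i) and (ii).

For (iii) we compare increments over windows of logarithmic length, following Erd\H os and R\'enyi \cite{ER}. Let $b=\|\phi\|_\infty$, $l=\lceil\sigma^2\log n/(2b^2)\rceil$ and $1/2<\tau<1$. Let $\Omega_n$ be the event that
\[
W(il)-W((i-1)l)\ge\tau\sqrt{2l\log n}\quad\text{for some }1\le i\le n/l .
\]
These increments are independent, and each satisfies the inequality with probability $n^{-\tau^2+o(1)}$. Hence $\sum_n\PP(\Omega_n^c)<\infty$. The increments of $\Sigma$ over the same windows are at most $bl$. So on $\Omega_n$,
\begin{equation}\label{lower}
2\max_{j\le n}|\Sigma_j-\sigma W(j)|\ge\sigma\tau\sqrt{2l\log n}-bl\ge\Big(\tau-\frac12\Big)\frac{\sigma^2}{b}\log n-b .
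\end{equation}
Apply the Borel--Cantelli lemma and let $\tau\to1$. \qed

\medskip
We also justify Remark~\ref{degenerate}. The function $\psi=\sum_{n\ge0}P^n\phi$ is bounded, and
\[
\Sigma_n=\sum_{j=1}^n\big(\psi(Z_j)-P\psi(Z_{j-1})\big)+P\psi(Z_0)-P\psi(Z_n).
\]
For the stationary chain the summands are martingale differences, and their common variance must be $\sigma^2$. If $\sigma=0$ they vanish, so $\Sigma_n$ is bounded. If $Z_n'$ is driven by the same maps from another initial condition, then $\sum_n\EE|\phi(Z_n)-\phi(Z_n')|<\infty$. So its sums are almost surely bounded too.

\subsection{Proof of Corollary \ref{C1}}
Use Theorem~\ref{T2}(ii) with $t=\log n$. The oscillation of $W$ on each interval $[j-1,j]$, $j\le n$, is at most $\log n$ outside an event of probability $O(1/n)$. Hence $Y_n$ is within $Cn^{-1/2}\log n$ of the Brownian motion $W(n\,\cdot)/\sqrt n$ outside an event of probability $O(1/n)$. This gives the upper bound.

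The event $\Omega_n$, with $\tau=3/4$, says that $W(n\,\cdot)/\sqrt n$ belongs to a certain closed subset of $C[0,1]$. The Wiener measure of this set tends to $1$. By \eqref{lower}, $Y_n$ is always at distance at least $cn^{-1/2}\log n$ from it. This gives the lower bound. \qed

\section{Decoupling the blocks. Proof of Theorem \ref{T3}}\label{p3}

In this section $C$ and $c$ are positive constants that may change from line to line. They never depend on the integers $N,L,M$ or on the point $x\in S$. The Fourier transform is $\widehat q(t)=\int e^{it\cdot y}q(dy)$. We identify densities with measures, and write $\|\cdot\|_1$ also for the total variation norm.

For $z\in\mathbb C$ let $P_zg=P(e^{z\phi}g)$. By Assumption~\ref{gap} this is an entire family of bounded operators on $\mathcal B$, and
\[
P_z^ng(x)=\EE_x\big(e^{z\Sigma_n}g(Z_n)\big).
\]
The operator $P_0$ has the simple eigenvalue $1$, and the rest of its spectrum lies in the disc of radius $\theta$. By analytic perturbation theory \cite[Chapter VII]{Kato}, on a disc around $0$ there are a holomorphic eigenvalue $e^{\Lambda(z)}$ with $\Lambda(0)=0$, a holomorphic rank one projection $\Pi_z$, and a constant $\kappa<\inf|e^{\Lambda(z)}|\le 1$ such that $\|P^n_z-e^{n\Lambda(z)}\Pi_z\|\le C\kappa^n$. Shrink the disc and put $r_z=\Pi_z1/\mu(\Pi_z1)$ and $\ell_z=\mu\circ\Pi_z$. Then
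\begin{equation}\label{spectral}
\big\|P_z^ng-e^{n\Lambda(z)}\ell_z(g)\,r_z\big\|\le C\kappa^n\|g\|,\qquad \ell_z(r_z)=1,\qquad r_0=1 .
\end{equation}
We have $e^{\Lambda(z)}=\lim\mu(P_z^{n+1}1)/\mu(P_z^n1)$ and $\Pi_z=\lim e^{-n\Lambda(z)}P^n_z$. Hence $\Lambda(z)$, $r_z(x)$ and $\ell_z(r_{z'})$ are real for real $z,z'$. Also $n^{-1}\log\EE_\mu e^{z\Sigma_n}\to\Lambda(z)$ uniformly near $0$. So $\Lambda'(0)=0$, and the limit \eqref{variance} exists and equals $\Lambda''(0)$. From now on $\sigma>0$, and we rescale $\phi$ so that $\sigma=1$.

\subsection{Approximating densities}
The function $e^{N\Lambda(it)}$ need not be a characteristic function. We show that it is one up to an exponentially small error, together with some of its variants.

Let $d\in\{1,2\}$. Let $\Psi$ and $g$ be bounded holomorphic functions on a polydisc centered at $0\in\mathbb C^d$, real at real points. Suppose that $g(0)=1$, $\Psi(0)=0$, $\nabla\Psi(0)=0$, and that $\Gamma_0$ is positive definite, where $\Gamma_h$ denotes the Hessian of $\Psi$ at $h$. For small $v\in\R^d$ let $h(v)$ be the small real solution of $\nabla\Psi(h)=v$, and put $\Psi^*(v)=v\cdot h(v)-\Psi(h(v))$. For $\varepsilon>0$ put
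\[
Q=[-\varepsilon,\varepsilon]^d,\qquad H_N(t)=g(it)\,e^{N\Psi(it)}\,\one_Q(t).
\]

\begin{lemma}\label{density}
Choose $\varepsilon$ small enough, then $a>0$ small enough. For all large $N$ there is a probability density $q_N$, positive on $[-aN,aN]^d$ and zero elsewhere, with the following properties.
\begin{enumerate}
\item[(a)] $\|\widehat q_N-H_N\|_2\le Ce^{-cN}$.
\item[(b)] Let $\chi$ be smooth, supported in the interior of $Q$, and equal to $1$ near $0$. If $\widehat v_N=\chi H_N$, then $\|q_N-v_N\|_1\le Ce^{-cN}$, with constants depending on $\chi$.
\item[(c)] For $y\in[-aN,aN]^d$,
\[
q_N(y)=\frac{\exp\big(-N\Psi^*(y/N)+O(|y|/N+N^{-1/2})\big)}{(2\pi N)^{d/2}\sqrt{\det\Gamma_0}},
\]
where the implied constant does not depend on $a$.
\end{enumerate}
All thresholds and constants depend on $g$ only through an upper bound for $|g|$ on the polydisc.
\end{lemma}

\begin{proof}
By Taylor's formula, for small $\varepsilon$ there are $c_0,C_0>0$ with
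\begin{equation}\label{taylor}
\re\Psi(h+it)\le\Psi(h)-c_0|t|^2\le C_0|h|^2-c_0|t|^2,\qquad h,t\in Q .
\end{equation}
The inverse Fourier transform of $H_N$ is
\[
u_N(y)=(2\pi i)^{-d}\int_{iQ}g(z)\,e^{N\Psi(z)-z\cdot y}\,dz .
\]
It is real, since $H_N(-t)=\overline{H_N(t)}$. Given $h\in Q$, replace the segment of integration in $z_j$ by the polygonal path $\gamma_j$ with vertices $-i\varepsilon$, $h_j-i\varepsilon$, $h_j+i\varepsilon$, $i\varepsilon$. This gives $u_N=u_N^h+b_N^h$, where $u_N^h$ is the integral over $h+iQ$ and $b_N^h$ is the integral over the rest of $\prod_j\gamma_j$. On that remaining part $|\im z|\ge\varepsilon$ and $|\re z|\le|h|$.

First let $y\in[-aN,aN]^d$ and take $h=h(y/N)$, so that $h=O(|y|/N)$. The constants in this paragraph do not depend on $a$. We have
\[
u_N^h(y)=\frac{e^{-N\Psi^*(y/N)}}{(2\pi)^d}\int_Qg(h+it)\,e^{N(\Psi(h+it)-\Psi(h)-it\cdot\nabla\Psi(h))}\,dt .
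\]
By \eqref{taylor}, the integrand differs from $g(h)e^{-Nt\cdot\Gamma_ht/2}$ by at most $C(|t|+N|t|^3)e^{-c_0N|t|^2}$. So the integral equals
\[
(2\pi/N)^{d/2}(\det\Gamma_0)^{-1/2}\big(1+O(|h|+N^{-1/2})\big).
\]
Moreover $e^{N\Psi^*(y/N)}|b_N^h(y)|\le Ce^{(Ca^2-c_0\varepsilon^2)N}\le Ce^{-c_0\varepsilon^2N/2}$ if $a$ is small. Hence, for small $a$ and large $N$, the function $u_N$ is positive on the cube and satisfies (c) there.

Now let $y$ lie outside the cube, so that $|y|_1=\sum_j|y_j|>aN$. Fix $s\in(0,\varepsilon)$ with $C_0ds^2\le\frac12\min(sa,c_0\varepsilon^2)$, and take $h_j=\pm s$ with $h_jy_j\ge0$. By \eqref{taylor}, $|u_N^h(y)|\le Ce^{-s|y|_1/2}$ and
\[
|b_N^h(y)|\le Ce^{-c_0\varepsilon^2N/2}\prod_j\int_{\gamma_j}e^{-y_j\re z_j}\,|dz_j|\le Ce^{-cN}\prod_j\frac1{1+|y_j|}.
\]
Thus $\tilde u_N=u_N\one_{[-aN,aN]^d}$ satisfies $\|\tilde u_N-u_N\|_2\le Ce^{-cN}$.

By \eqref{taylor} and Plancherel's theorem, $\|u_N\|_2\le C$ and $\|u_N-v_N\|_2\le Ce^{-cN}$. So $F=\tilde u_N-v_N$ satisfies $\|F\|_2\le Ce^{-cN}$. Also $\|\,|y|^2F\|_2\le CN^2$, because $\tilde u_N$ is supported in the cube and the second derivatives of $\chi H_N$ are $O(N^2)$. For $R\ge1$ and $d\le2$, the Cauchy--Schwarz inequality on $\{|y|\le R\}$ and on its complement gives
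\[
\|F\|_1\le CR\,\|F\|_2+CR^{-1}\,\|\,|y|^2F\|_2 .
\]
With $R=e^{cN/2}$ we see that $\|F\|_1$ is exponentially small. Since $\int v_N=1$, it follows that $\int\tilde u_N=1+O(e^{-cN})$. Then $q_N=\tilde u_N/\int\tilde u_N$, which does not depend on $\chi$, has all the stated properties.
\end{proof}

We apply the lemma three times, with the same $\varepsilon$ and $a$. One more smallness condition on $a$ is imposed in Section~\ref{dyadic}. Let $L$ be a large integer, and put
\[
e_L(t)=e^{L\Lambda(it)}\one_{[-\varepsilon,\varepsilon]}(t),\qquad K_L(t)=\Big(\frac{\sin t}{t}\Big)^L .
\]

\emph{The densities $p_N$.} These are obtained from $d=1$, $\Psi=\Lambda$ and $g=1$. By (b), used with cutoffs $\chi$ and $\chi^2$,
\begin{equation}\label{semigroup}
\|p_N*p_N-p_{2N}\|_1\le Ce^{-cN}.
\end{equation}

\emph{The signed densities $\rho_x$.} For $x\in S$, take $d=1$, $\Psi=\Lambda$ and $g(z)=1+(r_z(x)-1)/w(x)$. This $g$ is bounded uniformly in $x$. Let $p_L^x$ be the resulting density for $N=L$, and put $\rho_x=p_L+w(x)(p_L^x-p_L)$. By its construction, $\rho_x(y)$ is jointly measurable and vanishes for $|y|>aL$. It satisfies
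\begin{equation}\label{rho}
\int\rho_x=1,\qquad\|\rho_x\|_1\le3w(x),\qquad
\big\|\widehat\rho_x(t)-r_{it}(x)e_L(t)\big\|_{L^2(dt)}\le Cw(x)e^{-cL}.
\end{equation}

\emph{The density $q$ of a pair.} Take $d=2$, $N=L$,
\[
\Psi(z,z')=\Lambda(z)+\Lambda(z')+\log\frac{\sinh(z-z')}{z-z'},\qquad g(z,z')=\ell_z(r_{z'}).
\]
The Hessian at $0$ is the identity plus a positive semidefinite matrix. We get a probability density $q$ on $[-aL,aL]^2$ with
\begin{equation}\label{pair}
\|\widehat q-H\|_2\le Ce^{-cL},\qquad H(s,t)=e_L(s)\,e_L(t)\,K_L(s-t)\,\ell_{is}(r_{it}).
\end{equation}
Let $(U,U')$ have density $q$. Since $\ell_z(r_z)=1$, we have $H(t,t)=e_{2L}(t)$. Use (b) with the cutoff $\chi(s)\chi(t)$ and take images under $(y,y')\mapsto y+y'$. The image of $v_L$ has Fourier transform $\chi^2e_{2L}$. So (b) for $p_{2L}$ gives
\begin{equation}\label{sumlaw}
\|\mathrm{law}(U+U')-p_{2L}\|_1\le Ce^{-cL}.
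\end{equation}

\subsection{Replacing the blocks by independent pairs}
Let $\xi$ be a sum of $L$ independent uniform variables on $[-1,1]$, independent of the chain. Then $|\xi|\le L$, and the characteristic function of $\xi$ is $K_L$. Write $\delta_y$ for the Dirac mass at $y$, and consider the signed measures on $\R^2$
\[
\mathcal M_x=\EE_x\Big(\delta_{\Sigma_{2L}+\xi}\otimes\big(\delta_{-\xi}*\rho_{Z_{2L}}\big)\Big),\qquad
\mathcal M'_x=(\rho_x\otimes\delta_0)*q .
\]
The next lemma says that $\rho$ can be moved from the end of a block of the chain to its beginning, and that the block then turns into an independent copy of $(U,U')$.

\begin{lemma}\label{exchange}
For all large $L$ and all $x\in S$,
\[
\|\mathcal M_x-\mathcal M_x'\|_1\le C\big(w(x)+P^{2L}w(x)\big)e^{-cL}.
\]
\end{lemma}

\begin{proof}
Write $\approx$ between two functions of $(s,t)$ whose difference has $L^2(\R^2)$ norm at most $C(w(x)+P^{2L}w(x))e^{-cL}$. Since $\|K_L\|_2\le C$, Minkowski's inequality and \eqref{rho} give
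\[
\widehat{\mathcal M}_x(s,t)=K_L(s-t)\,\EE_x\big(e^{is\Sigma_{2L}}\widehat\rho_{Z_{2L}}(t)\big)
\approx K_L(s-t)\,e_L(t)\,P_{is}^{2L}r_{it}(x).
\]
For all real $s$ and $|t|\le\varepsilon$ we have $|P^{2L}_{is}r_{it}(x)|\le CP^{2L}w(x)$. If $|s|>\varepsilon$, then $|t|>\varepsilon/2$ or $|s-t|>\varepsilon/2$. Furthermore $\|e_L\|_2\le C$ and
\[
\int_{|t|>\varepsilon/2}\big(|e_L(t)|^2+K_L(t)^2\big)\,dt\le Ce^{-cL}.
\]
So the region $|s|>\varepsilon$ may be discarded. For $|s|\le\varepsilon$ we use \eqref{spectral}, and obtain
\[
\widehat{\mathcal M}_x(s,t)\approx K_L(s-t)\,e_L(t)\,e_L(s)^2\,\ell_{is}(r_{it})\,r_{is}(x)=r_{is}(x)\,e_L(s)\,H(s,t).
\]
On the other hand, $|\widehat\rho_x|\le3w(x)$ and $|H(s,t)|\le C\one_{[-\varepsilon,\varepsilon]}(t)$. So \eqref{pair} and \eqref{rho} give
\[
\widehat{\mathcal M'_x}(s,t)=\widehat\rho_x(s)\,\widehat q(s,t)\approx\widehat\rho_x(s)\,H(s,t)\approx r_{is}(x)\,e_L(s)\,H(s,t).
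\]
By Plancherel's theorem, $\mathcal M_x-\mathcal M'_x$ has a density whose $L^2$ norm obeys the same bound. Since $\phi$ is bounded, both measures are supported in $[-CL,CL]^2$. Passing to the $L^1$ norm thus costs a factor $CL$, which is absorbed by decreasing $c$.
\end{proof}

Let $M\ge2$, and let $\xi_1,\dots,\xi_M$ be independent copies of $\xi$, independent of the chain. Let $(U_i,U_i')$, $1\le i\le M$, be independent pairs with density $q$. Define $\mathbf V=(V_i)_{i=2}^M$ and $\mathbf V^*=(V_i^*)_{i=2}^M$ by
\[
V_i=\Sigma_{2iL}-\Sigma_{2(i-1)L}+\xi_i-\xi_{i-1},\qquad V_i^*=U'_{i-1}+U_i .
\]

\begin{proposition}\label{decouple}
For all large $L$, all $M\geq2$ and every initial distribution,
\[
\|\mathrm{law}(\mathbf V)-\mathrm{law}(\mathbf V^*)\|_1\le Ce^{-cL}\sum_{j=0}^M\EE w(Z_{2jL}).
\]
\end{proposition}

\begin{proof}
We may assume that the right side is finite. Let $\mathbf e_1,\dots,\mathbf e_{M+1}$ be the standard basis of $\R^{M+1}$. A superscript $[i]$ places a measure on $\R$ on the line $\R\mathbf e_i$, and a measure on $\R^2$ on the plane $\R\mathbf e_i+\R\mathbf e_{i+1}$. For $0\le j\le M$ put
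\[
\mathbf y_j=\sum_{i=1}^j\Big(\big(\Sigma_{2iL}-\Sigma_{2(i-1)L}+\xi_i\big)\mathbf e_i-\xi_i\,\mathbf e_{i+1}\Big)
\]
and
\[
\mathcal H_j=\EE\Big(\delta_{\mathbf y_j}*\rho^{[j+1]}_{Z_{2jL}}\Big)*q^{[j+1]}*\dots*q^{[M]} .
\]
There is no factor $q$ when $j=M$. By the Markov property at time $2(j-1)L$,
\[
\mathcal H_j-\mathcal H_{j-1}=\EE\Big(\delta_{\mathbf y_{j-1}}*\big(\mathcal M_{Z_{2(j-1)L}}-\mathcal M'_{Z_{2(j-1)L}}\big)^{[j]}\Big)*q^{[j+1]}*\dots*q^{[M]} .
\]
Because $q$ is a probability density, the convolutions do not increase the total variation norm. Summing over $j$ and using Lemma~\ref{exchange}, we bound $\|\mathcal H_M-\mathcal H_0\|_1$ by the right side of the proposition. Finally, project onto the coordinates $2,\dots,M$. Since $\int\rho_x=1$, the measure $\mathcal H_M$ projects to the law of $\mathbf V$, and $\mathcal H_0$ projects to the law of $\mathbf V^*$.
\end{proof}

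\subsection{The dyadic construction}\label{dyadic}
We now couple $\mathbf V^*$ with a Brownian motion. The variables $U_i+U_i'$ have standard deviation of order $\sqrt L$, so rescaling them and quoting \cite{KMT} would at best give an error of order $\sqrt L\log M$. To get an error of order $L$, we run the construction of \cite{KMT} directly on the densities $p_N$. We first prove the form of the quantile inequality that we need. Let $\Phi$ be the standard normal distribution function and $\bar\Phi=1-\Phi$.

\begin{lemma}\label{quantile}
There are absolute constants $\varepsilon_0,C_1>0$ with the following property. Let $0<\tau\le\beta$ and $R\ge2$ satisfy $\beta+\tau R\le\varepsilon_0$ and $e^{-3R^2/8}\le\beta$. Let $F$ be the distribution function of a density proportional to $e^{-u^2/2+\Delta(u)}\one_{[-R,R]}(u)$, where
\[
|\Delta(u)|\le(1+u^2)(\beta+\tau|u|).
\]
Then $|F^{-1}(\Phi(\eta))-\eta|\le C_1(1+|\eta|)(\beta+\tau|\eta|)$ for $|\eta|\le R/4$.
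\end{lemma}

\begin{proof}
All constants in this proof are absolute. Let $0\le x\le R/2$ and $\gamma=\beta+\tau x$. Let $G$ be a standard normal variable conditioned to exceed $x$, and let $D=(G^2-x^2)/2$. Since $e^{u^2/2}\bar\Phi(u)$ decreases, $\PP(D>t)\le e^{-t}$. In particular, $\PP(G>R)\le e^{-3R^2/8}\le\gamma$. Write
\[
(1+G^2)(\beta+\tau G)=(1+x^2)\gamma+\Theta,\qquad\Theta=\tau(1+x^2)(G-x)+2D(\beta+\tau G).
\]
We have $G-x\le\sqrt{2D}\le1+D$ and $x(G-x)\le D$. Hence $0\le\Theta\le3\gamma(1+D)^2$, and $\Theta\le\varepsilon_0(1+4D)$ when $G\le R$. For $\varepsilon_0\le1/8$ it follows that
\begin{align*}
\EE\big(e^{\Theta}\one_{G\le R}\big)&\le1+\EE\big(\Theta e^\Theta\one_{G\le R}\big)\le1+C\gamma,\\
\EE\big(e^{-\Theta}\one_{G\le R}\big)&\ge1-\PP(G>R)-\EE\Theta\ge1-C\gamma .
\end{align*}
So, for small $\varepsilon_0$,
\[
\int_x^Re^{\Delta}\,d\Phi=\bar\Phi(x)\,e^{O((1+x^2)\gamma)} .
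\]
The same estimate holds for the left tail. Taking $x=0$ in both shows that $\int_{-R}^Re^\Delta d\Phi=e^{O(\beta)}$. Thus $h=\Phi^{-1}\circ F$ satisfies
\[
|\log\bar\Phi(h(x))-\log\bar\Phi(x)|\le C(1+x^2)\gamma .
\]
On the interval $|u-x|\le(1+x)/4$, the derivative of $-\log\bar\Phi$ is at least $c(1+x)$. Decreasing $\varepsilon_0$, and arguing symmetrically for negative $x$, we conclude that
\[
|h(x)-x|\le C(1+|x|)(\beta+\tau|x|)\le(1+|x|)/4,\qquad|x|\le R/2 .
\]
In particular, $h(R/2)\ge R/4$ and $h(-R/2)\le-R/4$. So for $|\eta|\le R/4$ the point $x=h^{-1}(\eta)$ satisfies $|x|\le R/2$ and $1+|x|\le\frac43(1+|\eta|)$. Since $\tau\le\beta$, the last display gives the claim.
\end{proof}

Let $N$ be large and even, and let $Y,Y'$ be independent with density $p_{N/2}$. For $|y|<aN$, let $F_{N,y}$ be the conditional distribution function of $(Y-Y')/\sqrt N$ given $Y+Y'=y$. Its density is proportional to
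\[
p_{N/2}\Big(\frac{y+u\sqrt N}2\Big)\,p_{N/2}\Big(\frac{y-u\sqrt N}2\Big),\qquad|u|\le R:=\frac{aN-|y|}{\sqrt N}.
\]
Put $v=y/N$ and $v'=u/\sqrt N$. Since $(\Lambda^*)''(0)=1$,
\[
\frac N2\big(\Lambda^*(v+v')+\Lambda^*(v-v')-2\Lambda^*(v)\big)=\frac{u^2}2\big(1+O(|v|+|v'|)\big).
\]
By Lemma~\ref{density}(c), the density therefore has the form required in Lemma~\ref{quantile}, with
\[
\beta=C_2\big(|y|/N+N^{-1/2}\big),\qquad\tau=C_2N^{-1/2},
\]
where $C_2\ge1$ does not depend on $a$. Let $F_N$ be the distribution function with density $\sqrt Np_N(\sqrt Nu)$. After increasing $C_2$, this density also has the required form, with the values of $R,\beta,\tau$ that correspond to $y=0$.

Note that $\beta+\tau R=C_2(a+N^{-1/2})$. We now fix $a$ so small that $C_2a\le\varepsilon_0/2$. If $|y|\le aN/2$, then $R\ge a\sqrt N/2$, and Lemma~\ref{quantile} applies for all large $N$. So there is $C_3$ such that, for $|y|\le aN/2$ and $|\eta|\le a\sqrt N/8$,
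\begin{equation}\label{local}
\begin{split}
\sqrt N\,\big|F_{N,y}^{-1}(\Phi(\eta))-\eta\big|&\le C_3\big(1+\eta^2+y^2/N\big),\\
\sqrt N\,\big|F_N^{-1}(\Phi(\eta))-\eta\big|&\le C_3(1+\eta^2).
\end{split}
\end{equation}

\begin{proposition}\label{gauss}
Let $L$ be large and $M=2^J$ with $J\ge1$. The vector $\mathbf V^*$ can be coupled with a Brownian motion $W$ so that, outside an event of probability at most $CM^2e^{-cL}$,
\[
\Big|\sum_{i=2}^jV_i^*-W(t)\Big|\le CL\qquad\text{for all }1\le j\le M\text{ and }t\in[2(j-1)L,2jL].
\]
\end{proposition}

\begin{proof}
Put $N_0=2L$. Bisect $I_0=[0,MN_0]$ repeatedly, down to intervals of length $N_0$, which we call leaves. For each interval $I$ so obtained, let $W_I$ be the increment of $W$ over $I$ and let $g_I=W_I/\sqrt{|I|}$. If $I$ is not a leaf and has left and right halves $I'$ and $I''$, let $\eta_I=(W_{I'}-W_{I''})/\sqrt{|I|}$. The variables $g_{I_0}$ and $\eta_I$ are independent and standard normal. Define $Y_{I_0}=\sqrt{|I_0|}\,F^{-1}_{|I_0|}(\Phi(g_{I_0}))$ and, recursively,
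\[
u_I=F^{-1}_{|I|,Y_I}(\Phi(\eta_I)),\qquad Y_{I'}=\frac{Y_I+\sqrt{|I|}\,u_I}2,\qquad Y_{I''}=\frac{Y_I-\sqrt{|I|}\,u_I}2 .
\]
By induction $|Y_I|<a|I|$, so this is well defined.

\emph{The law of the leaves.} The variable $Y_{I_0}$ has density $p_{|I_0|}$. To pass from length $N$ to length $N/2$, we apply independently to each $Y_I$ a Markov kernel which sends $p_{N/2}*p_{N/2}$ to $p_{N/2}\otimes p_{N/2}$. Markov kernels contract the total variation norm. So, by \eqref{semigroup}, each of the $M-1$ bisections adds at most $Ce^{-cL}$ to the distance from the product law. The law of the leaf variables is thus within $CMe^{-cL}$ of $p_{2L}^{\otimes M}$. By \eqref{sumlaw}, we can realize the pairs $(U_i,U'_i)$ so that, outside an event of probability $CMe^{-cL}$, the $i$th leaf variable equals $U_i+U_i'$ for every $i$.

\emph{A good event.} Let $\alpha=\min(a/8,1/(3C_3))$. Let $\mathcal E$ be the event that, for every leaf $I$,
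\begin{equation}\label{good}
\sum_{K\supsetneq I}\big(1+\eta_K^2+g_K^2\big)\le\alpha^2N_0 ,
\end{equation}
where $K$ runs over the $J$ ancestors of $I$. If $K'$ is a half of $K$, then $g_{K'}=(g_K\pm\eta_K)/\sqrt2$, so $g_{K'}^2\le\frac34g_K^2+\frac32\eta_K^2$. Summing along the ancestors gives $\sum g_K^2\le4g_{I_0}^2+6\sum\eta_K^2$. So the sum in \eqref{good} is at most $J+7\Xi$, where $\Xi$ is chi-squared with $J+1$ degrees of freedom. Since $\EE e^{\Xi/4}=2^{(J+1)/2}$, a union bound over the leaves gives
\[
\PP(\mathcal E^c)\le2M^2e^{-\alpha^2N_0/28}.
\]

\emph{The error on $\mathcal E$.} Put $D_I=Y_I-W_I$ and $d_I=\frac12\sqrt{|I|}\,(u_I-\eta_I)$. Then $D_{I'}=D_I/2+d_I$ and $D_{I''}=D_I/2-d_I$. Hence
\[
|D_I|\le b_I:=|D_{I_0}|+\sum_{K\supsetneq I}|d_K| .
\]
We claim that $b_I\le\alpha N_0$ on $\mathcal E$ for every $I$. By \eqref{good} and \eqref{local}, $b_{I_0}\le C_3\alpha^2N_0\le\alpha N_0$. Suppose the claim holds for all ancestors $K$ of $I$. For each of them,
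\[
|Y_K|\le|g_K|\sqrt{|K|}+\alpha N_0\le2\alpha|K|,\qquad|\eta_K|\le\alpha\sqrt{|K|}.
\]
So \eqref{local} applies and gives
\[
|d_K|\le C_3\big(1+\eta_K^2+g_K^2+\alpha^2N_0^2/|K|\big).
\]
Since $\sum_K1/|K|\le1/N_0$, we get $b_I\le3C_3\alpha^2N_0\le\alpha N_0$. This proves the claim.

For $t\in N_0\mathbb Z\cap I_0$, let $e(t)$ be the sum of $D_I$ over the leaves $I\subset[0,t]$. At the midpoint of an interval $I$ that is not a leaf, $e$ equals $d_I$ plus the average of its values at the endpoints of $I$. By induction, $|e|\le b_I$ at both endpoints of every $I$. So $|e|\le\alpha N_0$ on $\mathcal E$. Consequently, outside an event of probability $CM^2e^{-cL}$,
\[
\Big|\sum_{i=1}^j(U_i+U_i')-W(2jL)\Big|\le2\alpha L,\qquad1\le j\le M .
\]
Finally, $\sum_{i=2}^jV_i^*=\sum_{i=1}^j(U_i+U_i')-U_1-U_j'$, and $|U_1|+|U_j'|\le2aL$. By the reflection principle, outside an event of probability $4Me^{-L/4}$ we have $|W(t)-W(2jL)|\le L$ for all $j\le M$ and $t\in[2(j-1)L,2jL]$. The proposition follows.
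\end{proof}

\subsection{Proof of Theorem \ref{T3}}
The random elements that we couple take values in Polish spaces. The couplings can therefore be glued, and transferred to an extension of the original probability space \cite[Theorem 6.10]{Kal}.

We have $\sum_{i=2}^jV_i=\Sigma_{2jL}-\Sigma_{2L}+\xi_j-\xi_1$. Since $\phi$ is bounded, this differs by at most $CL$ from $\Sigma_l$ whenever $2(j-1)L\le l\le2jL$. So if $\mathbf V=\mathbf V^*$ and the estimate of Proposition~\ref{gauss} holds, then
\begin{equation}\label{epoch}
\max_{l\le2LM}|\Sigma_l-W(l)|\le CL .
\end{equation}
By Propositions~\ref{decouple} and~\ref{gauss}, there is a coupling for which \eqref{epoch} fails with probability at most $CM^2e^{-cL}$. Given $n\ge2$ and $t\ge0$, let $M$ be the power of $2$ in $[n,2n)$, and let $L=\lceil C'(\log n+t)\rceil$ with $C'$ large. This proves (ii).

For (i), put $M_j=2^{2^j}$ and $L_j=L_02^j$ for $j\ge1$. Take the integer $L_0$ so large that the propositions apply and $\sum_jM_j^2e^{-cL_j}<\infty$. Divide time into epochs $(n_j,n_{j+1}]$, where $n_1=0$ and $n_{j+1}=n_j+2L_jM_j$. Let $\mathbf V_j$ be the vector $\mathbf V$ built from the $j$th epoch, with parameters $L_j,M_j$ and fresh noise variables. Let $(\mathbf V_j^*,W_j)$, $j\ge1$, be independent couplings given by Proposition~\ref{gauss} for the same parameters.

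Apply Proposition~\ref{decouple} conditionally on the chain up to time $n_j$ and on the noise of the earlier epochs. The conditional law of $\mathbf V_j$ is then at expected distance at most $CM_je^{-cL_j}$ from the law of $\mathbf V_j^*$. Replacing the vectors one at a time, starting from the last, we get
\begin{equation}\label{tails}
\big\|\mathrm{law}(\mathbf V_j,\dots,\mathbf V_l)-\mathrm{law}(\mathbf V^*_j,\dots,\mathbf V^*_l)\big\|_1\le C\sum_{i\ge j}M_ie^{-cL_i}.
\end{equation}
The bound does not depend on $l$, so it also holds for the infinite sequences. It tends to $0$ as $j\to\infty$.

We now use Goldstein's theorem \cite{Gol}: if two random sequences in a Polish space are such that the total variation distance between the laws of their tails from index $j$ tends to $0$, then they can be coupled so that almost surely they agree from some index on. So we may assume that $\mathbf V_j=\mathbf V_j^*$ for all large $j$. By the Borel--Cantelli lemma, almost surely \eqref{epoch} holds in all but finitely many epochs, for the sums started at time $n_j$ and the Brownian motion $W_j$.

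Let $W$ be the Brownian motion obtained by concatenating the independent paths $W_j|_{[0,2L_jM_j]}$. For $n_j<n\le n_{j+1}$,
\[
|\Sigma_n-W(n)|\le O(1)+C\sum_{i\le j}L_i=O(2^j)\qquad\text{almost surely.}
\]
For $j\ge2$ we have $n\ge M_{j-1}$, so $2^j\le2\log_2n$. This proves (i). \qed

\subsection{Proof of Corollary \ref{C2}}
By the duality between $P$ and $T$, the vector $(T^{n-1}x,\dots,Tx,x)$ has under $\mu$ the law of $(Z_1,\dots,Z_n)$ for the stationary chain. For this chain $\EE w(Z_n)=\mu(w)<\infty$.

Use the same epochs as above, but build $\mathbf V_j$ from the terms $\phi\circ T^i$, $n_j\le i<n_{j+1}$, read in decreasing order of $i$. Then $\mathbf V_l,\mathbf V_{l-1},\dots,\mathbf V_j$ come from consecutive stretches of a stationary chain. So \eqref{tails} still holds, the vectors now being replaced in the opposite order. As before, in all but finitely many epochs the sums read backwards stay within $CL_j$ of $W_j$. The sums read forwards then stay within $2CL_j$ of
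\[
t\mapsto W_j(2L_jM_j)-W_j(2L_jM_j-t),
\]
which is again a Brownian motion on $[0,2L_jM_j]$. Concatenating these paths proves the first assertion.

The transfer operator of the doubling map is that of the random iteration of $x/2$ and $(x+1)/2$ on $[0,1]$ with equal probabilities. This iteration satisfies the splitting condition for the usual order. H\"older functions are regular, and so are functions of bounded variation, being differences of bounded increasing functions. Assumption~\ref{gap} therefore holds by Section~\ref{p2}. \qed

\end{document}
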